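\documentclass[oneside,english]{amsart}
\usepackage{amssymb,amsthm,mathrsfs}
\usepackage[all]{xy}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ac}{A_{\mathrm{cris}}}
\DeclareMathOperator{\Gal}{Gal}
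\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Invariant Local Systems, Superrigidity, and Shimura Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove analogues over $\overline{\F}_p$ of the commensurator theorems of Margulis. On a correspondence of curves without a core, the simple factors of all invariant $l$-adic local systems are companions of one another and have type $A$. We determine their generic slopes. If the curves are complete and carry an invariant rank 2 local system with infinite monodromy, the correspondence comes from a Hecke correspondence of Shimura curves. This yields a purely group-theoretic criterion for Shimura curves modulo $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X\overset{f}{\leftarrow}Z\overset{g}{\rightarrow}Y$ be a correspondence of curves over a field $k$. It \emph{has no core} if $k(X)\cap k(Y)=k$ inside $k(Z)$. In characteristic 0 this condition singles out Shimura curves \cite{Ma,Mo}.

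\begin{thm*}
(Margulis, Mochizuki) In an \'etale correspondence of complex hyperbolic curves without a core, all three curves are Shimura curves.
\end{thm*}

Krishnamoorthy asked for a similar group-theoretic characterization of Shimura curves over $\F=\overline{\F}_p$ \cite{K1,K2}. There is no uniformization to work with, and he proposed to use a local system in its place.

\begin{defn}
An \emph{invariant local system} on a correspondence over $\F$ is a pair of semisimple $\Qb_l$-local systems $\sL_X,\sL_Y$, each defined over some finite field, with $f^*\sL_X\cong g^*\sL_Y$.
\end{defn}

His criterion \cite[Theorem 10.11]{K2} concerns an \'etale self-correspondence of a complete curve with an invariant local system of rank 2. It has two further hypotheses: the Frobenius traces are rational, and an associated Barsotti--Tate group is everywhere versally deformed. Neither is group-theoretic. The first excludes Shimura curves over totally real fields other than $\Q$, and the second excludes Igusa curves.

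We remove both hypotheses. The first step is a superrigidity theorem, which holds in every rank and does not require the curves to be complete. A \emph{simple factor} of a local system is a simple ideal in the Lie algebra of its geometric monodromy group, regarded as a local system on a finite cover.

\begin{thm*}
(Theorem \ref{A}) Suppose a correspondence of curves over $\F$ has no core and has an invariant local system with infinite monodromy.
\begin{enumerate}
\item All simple factors of all invariant local systems are companions of a single one, $\fs$.
\item The Lie algebra $\fs$ is $\mathfrak{sl}_n$ for some $n\ge2$.
\item The trace field $E$ of $\fs$ has exactly one place $v\mid p$ at which the crystalline companions are not isoclinic.
\item There is an integer $0<j<n$, prime to $n$, such that the nonzero generic slopes at $v$ are
\[
\pm\frac{1}{[E_v:\Q_p]\,j\,(n-j)},
\]
each with multiplicity $j(n-j)$.
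\end{enumerate}
\end{thm*}

For instance, a correspondence that preserves a local system with monodromy $Sp_{2g}$ ($g\geq 2$), or with exceptional monodromy, must have a core. The second step is arithmeticity.

\begin{thm*}
(Theorem \ref{B}) Let $X\leftarrow Z\rightarrow Y$ be a correspondence of complete curves over $\F$ without a core. Suppose it has an invariant rank 2 local system with infinite monodromy. Then it maps finitely onto the reduction modulo $p$ of a Hecke correspondence of Shimura curves.
\end{thm*}

Here $p$ is arbitrary and the correspondence need not be \'etale. The finite map is needed to account for Igusa curves and other ramified covers. We deduce a criterion that mentions only a Galois group. Let $K_\infty$ be the smallest extension of $\F(Z)$ that is Galois over both $\F(X)$ and $\F(Y)$.

\begin{cor*}
(Corollary \ref{C}) Let $X\leftarrow Z\rightarrow Y$ be an \'etale correspondence of complete curves over $\F$ without a core. Suppose $\Gal(K_\infty/\F(X))$ is an $l$-adic Lie group, $l\ne p$, whose Lie algebra is a form of $\mathfrak{sl}_2$. Then the correspondence maps finitely onto the reduction of a Hecke correspondence of Shimura curves.
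\end{cor*}

\begin{rem}
One should not expect $n=2$ in Theorem \ref{A}. For $j=1$ and any $n$, the slopes above are those of the one-dimensional Newton stratum in the unitary Shimura varieties of \cite{HT}, and this stratum is stable under prime-to-$p$ Hecke correspondences. We do not prove that every example with $n\ge3$ comes from a unitary Shimura variety.
\end{rem}

\begin{rem}
For Theorem \ref{A}, the slope filtration gives infinitesimal torsors over the function field. The absence of a core forces these torsors to be spectra of fields. A function field in one variable has only one purely inseparable extension of each degree, and this bounds the unipotent radical of the convergent monodromy group. D'Addezio's parabolicity theorem \cite{DA2} turns this into a bound on the whole monodromy group. Parabolicity plays a related role in the proof of the Hecke orbit conjecture \cite{DvH}, which uses local stabilizers and the rigidity theorems of Chai and Oort inside a given Shimura variety. Here there is no ambient Shimura variety.

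For Theorem \ref{B}, the main task is to construct a quotient curve on which the Barsotti--Tate group is versal. We do so by deforming divisors on Drinfeld's moduli surfaces of shtukas; these divisors are analogous to the cycles of \cite{TX}. The final step, lifting to characteristic 0 following Xia \cite{Xia} and applying the theorem of Margulis, is the strategy of \cite[Section 10]{K2}.
\end{rem}

The sections are arranged as follows.
\begin{itemize}
\item Section \ref{Slie} attaches a crystalline Lie algebra to an invariant local system.
\item Section \ref{Stors} studies invariant infinitesimal torsors.
\item Section \ref{Ssup} proves Theorem \ref{A}.
\item Section \ref{Ssht} constructs and deforms divisors on moduli of shtukas.
\item Section \ref{Sshim} proves Theorem \ref{B}.
\end{itemize}

\section{Conventions and Notation}

\begin{enumerate}
\item $\F$ is an algebraic closure of $\F_p$, $W=W(\F)$, and $l\ne p$. Curves are smooth and connected over $\F$.
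\item We fix a correspondence $X\leftarrow Z\rightarrow Y$ without a core. Its maps are finite and generically separable.
\item $K$ is a separable closure of $\F(Z)$, and $\Omega$ is the algebraic closure of $K$. Thus $[K^{1/p}:K]=p$.
\item $\Gamma\subset\Aut(K/\F)$ is the group generated by $\Gal(K/\F(X))$ and $\Gal(K/\F(Y))$. Because there is no core, \emph{every finite index subgroup of $\Gamma$ has fixed field $\F$ in $\Omega$}. Indeed, the symmetric functions of a finite orbit have $p$-powers in $\F(X)\cap\F(Y)$.
\item Local systems are semisimple and defined over some finite field. Their geometric monodromy groups therefore have semisimple identity component. On a curve over a finite field, an irreducible lisse sheaf with finite determinant has companions at all primes, including $p$. They are determined by their Frobenius polynomials \cite{La2,Abe}, and they have the same monodromy group when that group is connected \cite{Ch,DA1}. The \emph{trace field} is generated by the coefficients of the Frobenius polynomials.
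\item Slopes are normalized by $v_p(p)=1$, and the slope filtration is increasing. An object is \emph{constant} if it is pulled back from $\F$. Isoclinic $F$-isocrystals over $K$ and over $\F[[s]]$ are constant.
\item BT stands for Barsotti--Tate. The Dieudonn\'e functor is fully faithful over curves, over $\F[[s]]$, and over $K$ \cite{dJ1}. An $F$-isocrystal on a curve with slopes in $[0,1]$ comes from a BT group; see the proof of \cite[Corollary 7.8]{K2}.
\item An \emph{orbicurve} is the quotient stack of a curve by a finite group. As in \cite{Mo,K1}, a \emph{Shimura curve} is the quotient of the upper half plane by an arithmetic Fuchsian group, with no congruence condition. A \emph{Hecke correspondence} is a finite \'etale correspondence of such orbicurves.
\end{enumerate}

\section{The crystalline Lie algebra}\label{Slie}

Let $\fs$ be a simple factor of $\sL_X$. On a finite \'etale cover of $X$, and over a large finite field, $\fs$ is a lisse sheaf of Lie algebras whose arithmetic and geometric monodromy groups both equal the adjoint group. Its Frobenius structure is unique, since as a geometric sheaf of Lie algebras it has no nontrivial automorphisms. By Goursat's lemma, two such sheaves either are isomorphic or have joint monodromy equal to the product. In particular the trace field of $\fs$ does not change on further covers.

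We take function fields of covers inside $K$, and identify sheaves that agree on a further cover. Then $\sL_X$ and $\sL_Y$ have the same simple factors. Both Galois groups generating $\Gamma$ permute these factors, so $\Gamma$ does.

Fix an invariant local system with infinite monodromy. Let $\fs_1,\dots,\fs_r$ represent its simple factors up to companionship, all defined on a cover $X'$. Let $E_i$ be the trace field of $\fs_i$. For $\tau\colon E_i\to\Qb_p$, let $\fs_{i,\tau}$ be the corresponding crystalline companion.

\begin{lem}\label{lie}
There is a Lie algebra $\fg$ in overconvergent $F$-isocrystals on $X'$, with coefficients in $\Q_p$, such that:
\begin{enumerate}
\item $\fg\otimes\Qb_p\cong\bigoplus_{i,\tau}\fs_{i,\tau}$, and the geometric monodromy group of $\fg$ is its adjoint group;
\item $\gamma^*\fg_K\cong\fg_K$ as Lie algebras, for all $\gamma\in\Gamma$;
\item for each $i$, some $\fs_{i,\tau}$ has a nonzero generic slope.
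\end{enumerate}
\end{lem}

\begin{proof}
By restriction of coefficients, choose $\mathcal E$ with coefficients in $\Q_p$ such that $\mathcal E\otimes\Qb_p$ is a sum of the $\fs_{i,\tau}$ with positive multiplicities. Let $\fg\subset\End(\mathcal E)$ be the Lie algebra of its geometric monodromy group. The $\fs_{i,\tau}$ are pairwise non-isomorphic, so Goursat's lemma gives (1). The object $\fg$ depends only on the set $\{\fs_{i,\tau}\}$, and its formation commutes with passage to covers. This set is stable under $\Gamma$, which gives (2). If (3) failed, all crystalline companions of $\fs_i$ would be unit-root. Then $\fs_i$ would have finite monodromy by \cite[Theorem 1.4]{Ko}; see also \cite[Lemma 7.3]{K2}.
\end{proof}

Let $X^\circ\subset X'$ be a dense open set on which the slopes of $\fg$ are constant. Let $\fu\subset\fp\subset\fg|_{X^\circ}$ be the parts of slope $<0$ and $\le0$. The parabolicity theorem \cite[Theorem 1.1.1]{DA2} says that the monodromy group of the convergent isocrystal $\fg|_{X^\circ}$ is the stabilizer of the slope filtration in the overconvergent monodromy group. It is thus the parabolic group $P$ with Lie algebra $\fp$. Its unipotent radical $U$ has Lie algebra $\fu\neq0$.

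Multiplication by $\lambda$ on the slope $\lambda$ part of $\mathrm{gr}\,\fg$ is a derivation. It equals $\mathrm{ad}(\nu)$ for a unique section $\nu$ of $\fp/\fu$, which is horizontal and fixed by Frobenius. Put $\fa=\fu/[\fu,\fu]$. The preimage in $\fp/[\fu,\fu]$ of the line spanned by $\nu$ is an extension
\begin{equation}\label{ext}
0\to\fa\to\mathcal V\to\mathbf 1\to0 .
\end{equation}
It is canonically attached to the Lie algebra $\fg$. The group $U$ acts trivially on $\fa$, and the center of $P/U$ separates the graded pieces of $\fa$. So $\fa$ is a direct sum of isoclinic objects, and $\fa_K$ is constant.

\begin{prop}\label{nondeg}
The slopes of $\fa$ lie in $[-1,0)$. The pushout of $\mathcal V_K$ to a nonzero quotient of $\fa_K$ is never split.
\end{prop}

\begin{proof}
For $\xi\in\fu$, the element $\exp(\xi)$ moves a lift of $\nu$ by $[\xi,\nu]$, and $\mathrm{ad}(\nu)$ is invertible on $\fa$. Thus $U$ acts nontrivially on the pushout of $\mathcal V$ to any nonzero quotient of $\fa$ over $X^\circ$. No such pushout splits.

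By \cite[Theorem 1.1.5]{DK}, consecutive generic slopes of an indecomposable $F$-isocrystal differ by at most 1. So an extension of $\mathbf 1$ by an isoclinic object of slope $<-1$ splits. This proves the first assertion.

As $\fa_K$ is semisimple, it has a largest quotient on which the extension splits. That quotient is stable under $\Gal(K/\F(X'))$. Isoclinic objects are described by Galois representations, so it comes from a quotient of $\fa$ over $X^\circ$. The splitting is unique because $\fa$ has no slope 0, so it descends to $\F(X')$. It extends to $X^\circ$ because restriction to the generic point is fully faithful \cite[Theorem 1.1]{dJ2}. Hence the quotient is zero.
\end{proof}

\section{Infinitesimal torsors}\label{Stors}

For a connected BT group $H$ over $\F$, put
\[
T_pH=\varprojlim H[p^m],\qquad Q(H)=\mathrm{Ext}^1_K(\Q_p/\Z_p,H)=\varprojlim H^1_{\mathrm{fppf}}(K,H[p^m]).
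\]
Elements of $Q(H)$ are $T_pH$-torsors over $K$. Isogenies induce injections on $Q$, because their kernels have no nonzero $K$-points.

\begin{defn}
A class $\kappa\in Q(H)\otimes\Q$ is \emph{nondegenerate} if it remains nonzero in every nonzero quotient of $H$. A class in $Q(H)$ is \emph{minimal} if the torsor does not reduce to a proper closed $\F$-subgroup of $T_pH$.
\end{defn}

Minimal torsors are those that Nori calls reduced.

\begin{lem}\label{min}
Let $\kappa$ be nondegenerate. Among the BT groups equipped with a quasi-isogeny to $H$, there is exactly one, $H'$, for which $\kappa$ lies in $Q(H')$ and is minimal.
\end{lem}

\begin{proof}
We may assume $\kappa\in Q(H)$. A torsor under a finite connected group has one point. So it reduces to a given subgroup in at most one way, and two reductions intersect in a reduction. Passing to the limit, there is a smallest closed subgroup $T\subset T_pH$ to which $\kappa$ reduces. It corresponds to a submodule of the covariant Dieudonn\'e module of $H$. By nondegeneracy this submodule has full rank. Therefore $T=T_pH'$ for an isogeny $H'\to H$. Uniqueness follows because $T$ is the smallest such subgroup.
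\end{proof}

\begin{lem}\label{field}
Let $N$ be a finite connected commutative group scheme over $\F$, and let $\mathcal P$ be an $N$-torsor over $K$ whose class has finite $\Gamma$-orbit. If $\mathcal P$ does not reduce to a proper $\F$-subgroup of $N$, then $\mathcal P$ is the spectrum of a field.
\end{lem}

\begin{proof}
Let $\Gamma_0$ be the stabilizer of the class, and put $\mathcal P'=\mathcal P_{\mathrm{red}}$. There is a unique point $e\in\mathcal P(\Omega)$. It identifies $\mathcal P_\Omega$ with $N_\Omega$, and $\mathcal P'_\Omega$ with a closed subscheme of $N_\Omega$. For $\gamma\in\Gamma_0$, an isomorphism $\gamma^*\mathcal P\cong\mathcal P$ preserves both $\mathcal P'$ and $e$. The ideal of this subscheme is therefore a $\Gamma_0$-stable $\Omega$-subspace of $\Omega\otimes_\F\cO(N)$. Such a subspace is defined over $\Omega^{\Gamma_0}=\F$. Thus $\mathcal P'_\Omega=e+N'_\Omega$ for a closed subscheme $N'\subset N$.

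The subschemes $\mathcal P'\times\mathcal P'$ and $\mathcal P'\times N'$ of $\mathcal P'\times\mathcal P\cong\mathcal P'\times N$ agree after the faithfully flat base change $e\colon\Spec\Omega\to\mathcal P'$. So they agree. It follows that $\mathcal P'+N'\subset\mathcal P'$. Hence $N'$ is a subgroup and $\mathcal P'$ is a reduction to $N'$. By hypothesis $N'=N$, so $\mathcal P'=\mathcal P$.
\end{proof}

By Proposition \ref{nondeg}, $\mathcal V^\vee$ is the contravariant Dieudonn\'e isocrystal of a BT group. Over $K$ this group is, up to isogeny, an extension of $\Q_p/\Z_p$ by a constant connected group $H$ with isocrystal $\fa_K^\vee$. Its class $\kappa$ is nondegenerate. We choose $H$ so that $\kappa$ is minimal.

\begin{prop}\label{dimone}
The group $H$ has dimension 1, and the torsor $\kappa$ is $\Spec\Omega\to\Spec K$. Under the resulting isomorphism
\[
\Omega\otimes_K\Omega\cong\Omega\otimes_\F\cO(T_pH),
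\]
the group $\Gamma$ acts on the second factor through $\Aut(H)$.
\end{prop}

\begin{proof}
Let $\gamma\in\Gamma$. Since \eqref{ext} is canonical, Lemma \ref{lie}(2) gives $\gamma^*\kappa=a_\gamma\kappa$ for a self-quasi-isogeny $a_\gamma$ of $H$. Both $\kappa$ and $\gamma^*\kappa$ are minimal, so $a_\gamma\in\Aut(H)$ by Lemma \ref{min}. The group $\Aut(H)$ acts on $H[p^m]$ through a finite quotient. Thus Lemma \ref{field} applies to the $H[p^m]$-torsor $\mathcal P_m$ defined by $\kappa$. It is the spectrum of a purely inseparable extension of $K$.

The kernel of Frobenius $H^{(1/p)}\to H$ is a quotient of $H[p]$ of order $p^{\dim H}$. It is killed by Frobenius, so the corresponding quotient of $\mathcal P_1$ is the spectrum of a subfield of $K^{1/p}$. Therefore $p^{\dim H}\le p$. The degrees of the $\mathcal P_m$ are unbounded, so their limit is $\Spec\Omega$. The last assertion follows from $\gamma^*\kappa=a_\gamma\kappa$.
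\end{proof}

In particular, if $h$ is the height of $H$, then $\fa_K$ is simple, of rank $h$ and slope $-1/h$.

\section{Superrigidity}\label{Ssup}

We now use the torsor of Proposition \ref{dimone} to control all of $\fu$. We describe isocrystals over $K$ by descent from $\Omega$, as in \cite{Dr2}.

\begin{prop}\label{comm}
The Lie algebra $\fu$ is commutative.
\end{prop}

\begin{proof}
Put $T=T_pH$, $R=\Omega\otimes_K\Omega$, and $A=\Ac(\cO(T))$. As $\dim H=1$, we have $\cO(T)\cong\F[u^{1/p^\infty}]/(u)$. So $A$ has the topological $W$-basis $e_a=[u^a]/\lfloor a\rfloor!$, for $a\in\Z[1/p]_{\ge0}$. By Proposition \ref{dimone},
\[
\Ac(R)=W(\Omega)\,\widehat\otimes_W A .
\]
Each element of $A/p^m$ is fixed by all automorphisms of $H$ that are congruent to 1 modulo a large power of $p$. It therefore has finite $\Gamma$-orbit.

By Dieudonn\'e--Manin, $\fg_\Omega$ is the base change of a canonical isocrystal $V$ over $\F$. Write $\fu_V\subset V$ for the part of negative slope. Comparing the two pullbacks of $\fg_\Omega$ to $R$ gives a descent datum
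\[
\delta\in\Aut\big(V\otimes_W\Ac(R)\big).
\]
It preserves the bracket and commutes with Frobenius. It preserves the slope filtration and is the identity on the graded pieces, since these are constant over $K$.

\emph{Step 1: the entries of $\delta$ lie in $A[1/p]$.} Let $\mathcal C$ be the $W[1/p]$-span of the entries. By Lemma \ref{lie}(2), $\gamma(\delta)$ is conjugate to $\delta$ by an automorphism of $V$, for each $\gamma\in\Gamma$. So $\mathcal C$ is stable under $\Gamma$. Then $\mathcal C^\circ=\mathcal C\cap\Ac(R)$ is a stable $W$-lattice, and $\mathcal C^\circ/p^m$ embeds in $W_m(\Omega)\otimes A/p^m$.

Each of the two Galois groups generating $\Gamma$ has finite orbits on this ring, and hence acts on $\mathcal C^\circ/p^m$ through a finite group. Finitely many invertible matrices over $W_m(\F)$ generate a finite group. Therefore $\Gamma$ acts on $\mathcal C^\circ/p^m$ through a finite group.

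Write an element of $\mathcal C^\circ/p^m$ as a finite sum $\sum x_ae_a$ with $x_a\in W_m(\Omega)$. A finite index subgroup of $\Gamma$ fixes this element and the $e_a$ that occur. It then fixes each $x_a$, so $x_a\in W_m(\F)$. As $m$ is arbitrary, $\mathcal C^\circ\subset A$.

\emph{Step 2: the coefficients of $\log\delta$ commute.} By Step 1, the cocycle condition over $\Omega\otimes_K\Omega\otimes_K\Omega$ becomes
\[
\delta(t_1+t_2)=\delta(t_1)\,\delta(t_2)
\]
over $\Ac(\cO(T\times T))=A\,\widehat\otimes A$. The group $T$ is commutative, so $\delta(t_1)$ and $\delta(t_2)$ commute. Now $\log\delta$ is a derivation that lowers the slope filtration. Hence $\log\delta=\sum_a\mathrm{ad}(\xi_a)e_a$ with $\xi_a\in\fu_V$. Comparing coefficients of $e_a\otimes e_b$ gives $[\xi_a,\xi_b]=0$.

\emph{Step 3: the $\xi_a$ generate $\fu_V$.} Their span $\mathfrak b$ is stable under Frobenius, because $\delta$ commutes with Frobenius. In particular it is stable under $\mathrm{ad}(\nu)$. Push out $\mathcal V_K$ to the quotient $\fu_V/(\mathfrak b+[\fu_V,\fu_V])$ of $\fa_K$. The descent datum of this pushout is the identity. So the vector that splits it over $\Omega$ has equal pullbacks to $\Ac(R)$.

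Such a vector comes from a horizontal vector over $K$. To see this, let $\cO_K\subset W(\Omega)$ be a Cohen ring of $K$, and let $\cO_K\langle y\rangle$ be the divided power envelope of its diagonal. Modulo $p^m$, the ring $\Ac(R)$ is faithfully flat over $\cO_K\langle y\rangle$, and its fiber at $y=0$ is $W(\Omega)\otimes_{\cO_K}W(\Omega)$. Flat descent shows that the vector is defined over $\cO_K[1/p]$. Its two pullbacks to $\cO_K\langle y\rangle$ then agree, so it is horizontal.

By Proposition \ref{nondeg} the quotient is zero. So the commutative subalgebra $\mathfrak b$ generates the nilpotent Lie algebra $\fu_V$.
\end{proof}

\begin{thm}\label{A}
Suppose the correspondence has an invariant local system with infinite monodromy. Then all simple factors of all invariant local systems are companions of a single one, $\fs$, of type $\mathfrak{sl}_n$. Its trace field $E$ has exactly one place $v\mid p$ at which the companions are not isoclinic. Put $d=[E_v:\Q_p]$. For some $0<j<n$ prime to $n$, the nonzero generic slopes at $v$ are $\pm1/(dj(n-j))$, each with multiplicity $j(n-j)$.
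\end{thm}

\begin{proof}
Direct sums of invariant local systems are invariant, so it is enough to treat one at a time. The Lie algebra $\fg$ is a direct sum over pairs $(i,w)$, where $w\mid p$ is a place of $E_i$. By Propositions \ref{dimone} and \ref{comm}, $\fu_K=\fa_K$ is simple. So exactly one pair contributes to $\fu$. By Lemma \ref{lie}(3), every $i$ contributes. Hence $r=1$, and there is one non-isoclinic place $v$.

Let $\breve E$ be the completed maximal unramified extension of $E_v$, with its normalized valuation. The $v$-part of $V$ corresponds to an absolutely simple Lie algebra over $\breve E$ with a Frobenius $\Phi$ relative to $E_v$. Let $G$ be its adjoint group. We now write $P\subset G$ and $\fu$ for the corresponding parabolic subgroup and nilradical. Since $\fa_K$ has rank $h$ and slope $-1/h$, the determinant of $\Phi$ on $\fu$ has valuation $-1$.

As $\fu$ is commutative, $P$ is a maximal parabolic attached to a simple root that has coefficient 1 in the highest root. The character group of $P$ is infinite cyclic. Write $\det(\mathrm{Ad}|_\fu)=\chi^\mu$, with $\chi$ a generator and $\mu>0$.

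We claim that $\mu=1$. The group $G$ is quasi-split by Steinberg's theorem. Choose a pinning for which $P$ is standard, and write $\Phi=\mathrm{Ad}(b)\sigma$, where $b\in G(\breve E)$ and $\sigma$ is semilinear and preserves the pinning. Then $\sigma(P)$ is standard and conjugate to $P$. So $\sigma(P)=P$ and $b\in P(\breve E)$. Since $\sigma$ preserves a lattice, $\mu\cdot\mathrm{val}\,\chi(b)=-1$. This proves the claim.

Concretely, the sum of the roots in $\fu$ is $\mu$ times a primitive vector of the root lattice. The values are as follows.
\[
\begin{array}{l|l}
\text{type and simple root}&\mu\\\hline
A_{n-1},\ \alpha_j&\gcd(j,n-j)\\
B_m,\ \alpha_1\quad(m\ge2)&2m-1\\
C_m,\ \alpha_m\quad(m\ge3)&m+1\ (m\text{ even}),\quad(m+1)/2\ (m\text{ odd})\\
D_m,\ \alpha_1\quad(m\ge4)&m-1\\
D_m,\ \alpha_{m-1},\alpha_m\quad(m\ge4)&m-1\ (m\text{ even}),\quad(m-1)/2\ (m\text{ odd})\\
E_6,\ \alpha_1,\alpha_6&4\\
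E_7,\ \alpha_7&9
\end{array}
\]
Only the first row allows $\mu=1$. In that case $h=dj(n-j)$, which gives the slopes.
\end{proof}

\section{Divisors on moduli of shtukas}\label{Ssht}

From now on $X$ is complete and $\fs$ has type $\mathfrak{sl}_2$. Choose a finite \'etale cover $C$ of $X$, defined over $\F_q$ with $q$ a square, on which $\fs=\mathrm{ad}\,\sL$ for a rank 2 sheaf $\sL$ with trivial determinant. Companions of $\sL$ with the same adjoint differ by quadratic characters. After enlarging $C$ and $q$, we may therefore assume that $\sL$ has trace field $E$. This field is totally real, as $\sL$ is self-dual and pure of weight 0.

The letter $\tau$ now runs over embeddings $E\to\Qb_\ell$ for all primes $\ell$, including $p$, and $\sL_\tau$ is the corresponding companion. We write $\tau\mid v$ if $\tau$ induces $v$. For $\tau\nmid v$ the companion is \'etale or unit-root, so it is a representation of $\pi_1(C)$; fix a stable lattice $\Lambda_\tau$ in it. Fix $\tau_0$ above $l$, and enlarge $C$ so that $\Lambda_{\tau_0}/l^2$ is constant.

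For $\tau\mid v$ the generic slopes of $\sL_\tau$ are $\pm1/2d$, by Theorem \ref{A}. By \cite[Proposition 7.4]{K2}, after enlarging $q$, a constant twist has coefficients in $E_v$ and generic slopes $0,1/d$. Forgetting the coefficients gives an $F$-isocrystal of rank $2d$ whose slopes lie in $[0,1]$ and sum to 1. We obtain a BT group $\sG$ on $C$ of height $2d$ and \emph{dimension 1}. After an isogeny, the ring of integers $\cO$ of $E_v$ acts on $\sG$.

Thus $\sG$ is a one-dimensional BT $\cO$-module of relative height 2. By Lubin--Tate theory, each fiber $\sG_x$ has equal characteristic deformation ring $\F[[t_x]]$. We call $x$ \emph{supersingular} if $\sG_x$ is connected, and \emph{ordinary} otherwise. The supersingular set is finite. It is nonempty, since otherwise the slope filtration on the complete curve $C$ would make $\sL_\tau$ reducible.

Over $K$, the group $\sG$ is an extension of $E_v/\cO$ by a constant one-dimensional group $H_0$. Its class in $Q(H_0)$ is nonzero by Proposition \ref{nondeg}. Call $\sG$ \emph{minimal} if this class is minimal. The next lemma is the analogue of \cite[Lemma 8.8]{K2}.

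\begin{lem}\label{G}
After an isogeny, $\sG$ is minimal. In that case:
\begin{enumerate}
\item for each $x$, the map $\F[[t_x]]\to\widehat\cO_{C,x}$ is finite and generically separable;
\item for $\gamma\in\Aut(K/\F)$, every $\cO$-linear quasi-isogeny $\sG_K\to\gamma^*\sG_K$ is an $E_v^*$-multiple of an isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
Groups isogenous to $H_0$ have dimension 1, so their endomorphism rings are maximal orders and contain $\cO$. Lemma \ref{min} therefore gives a canonical minimal $\cO$-module isogenous to $\sG_K$. It is the quotient of $\sG_K$ by a Galois-stable finite subgroup, and we divide $\sG$ by the closure of this subgroup.

By minimality, the torsor under the kernel of $H_0^{(1/p)}\to H_0$ is $\Spec K^{1/p}$. It stays nontrivial over separable extensions of $K$. If $t_x$ mapped to a $p$-th power, $\sG$ would be a Frobenius pullback over $\widehat\cO_{C,x}$. The torsor would then be trivial over the separable closure of the fraction field of $\widehat\cO_{C,x}$. This proves (1). For (2), scale the quasi-isogeny to be an isomorphism on \'etale quotients, and use the uniqueness in Lemma \ref{min}.
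\end{proof}

We take $\sG$ minimal. Let $\Fr\colon C\to C$ be the $\F$-linear $q$-Frobenius. The spaces in the next proposition play the role of spaces of isogenies between abelian varieties.

\begin{prop}\label{N}
For each $(x,y)\in(C\times C)(\F)$ there is a finite-dimensional $E$-vector space $N(x,y)$, with a totally definite form $\langle\,,\rangle$ and $\tau$-linear realizations
\[
N(x,y)\to\Hom(\sL_{\tau,x},\sL_{\tau,y}),\qquad c\mapsto c_\tau .
\]
Those with $\tau\mid v$ come from a realization $c\mapsto c_v\in\Hom_\cO(\sG_x,\sG_y)\otimes\Q$. These data have the following properties.
\begin{enumerate}
\item The quadratic form $\det c_\tau$ is a nonzero multiple of $\tau\langle c,c\rangle$.
\item $N(x,x)$ has a nonzero element $c_0$ whose realizations are scalars.
\item There are isomorphisms $\phi_\tau\colon\sL_\tau\to\Fr^*\sL_\tau$ such that $c\mapsto c\phi$ is a bijection $N(\Fr\,x,y)\to N(x,y)$.
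\item If $c\ne0$ and $c_v$ extends along an arc $\Spec\F[[s]]\to C\times C$ through $(x,y)$, then the arc is not Zariski dense.
\item Let $B\to C\times C$ be a map from a complete curve, taking $w$ to $(x,y)$. Suppose $c_v$ extends over $\widehat\cO_{B,w}$. After replacing $(B,w)$ by a finite cover, $c$ extends to an \emph{algebraic family}: every $c_\tau$ extends to a morphism over $B$, and at each closed point these morphisms realize an element of $N$.
\end{enumerate}
\end{prop}

By (1), each realization is injective on $N(x,y)\otimes_{E,\tau}\Qb_\ell$, and nonzero elements of $N(x,y)$ have invertible realizations.

Let $\Sht\to C\times C$ be the stack of rank 2 shtukas $\mathcal F\subset\mathcal F'\supset{}^\sigma\mathcal F$ without level structure, modulo tensoring with a fixed line bundle of degree 1. Here ${}^\sigma\mathcal F$ is the pullback by the Frobenius of the test scheme. The stack is smooth of relative dimension 2. Let $\pi$ be the unramified cusp form attached to $\sL$. We use three known results.
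\begin{itemize}
\item[(S1)] Each sufficiently large Harder--Narasimhan truncation of $\Sht$ has a compactification $\mathcal Y$ with finite stabilizers, smooth and proper over $C\times C$, with relative normal crossings boundary \cite{La1}. It is a quotient in the sense of geometric invariant theory \cite{Ng}. In particular, locally on $C\times C$ it is a quotient stack by a linear group, and its coarse space is projective.
\item[(S2)] At the geometric generic point of $C\times C$, the Hecke module $H^2_c(\Sht,\Qb_l)$ is the direct sum of its $\pi$-eigenspace and a module having no subquotient with the eigenvalues of $\pi$. The eigenspace is $\Hom(\mathrm{pr}_1^*\sL,\mathrm{pr}_2^*\sL)(-1)$. The same holds for the conjugates of $\pi$. See \cite{Dr1}, and also \cite{Xue}.
\item[(S3)] For a smooth projective scheme over $\F[[s]]$, a multiple of a line bundle on the special fiber lifts if its crystalline Chern class extends to a horizontal section \cite[Section 3]{Mor}.
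\end{itemize}

\begin{proof}[Proof of Proposition \ref{N}]
\emph{Step 1: charts.} Fix a large truncation. We claim that each closed point $b$ has a neighborhood $D\subset C\times C$ with a smooth projective family of surfaces $S\to D$ and a generically finite surjection $S\to\mathcal Y|_D$, defined over a finite field.

We use the method of \cite{KV}. Let $\mathcal W$ be a vector bundle on $\mathcal Y$ on which the stabilizers act faithfully. On $\mathbb P(\mathcal W^{\oplus m}\oplus\cO_{\mathcal Y}^{\oplus m})$, stabilizers are trivial wherever the first $m$ coordinates span $\mathcal W$ and the last $m$ are not all zero. For large $m$ the remaining locus has codimension at least 3 in each fiber. The coarse space is projective. By Bertini, a general complete intersection $S$ of relative dimension 2 is smooth and avoids this locus over $b$, hence over a neighborhood of $b$. It meets every fiber of the projective bundle, so it surjects onto $\mathcal Y|_D$.

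\emph{Step 2: the projector.} For a smooth projective surface, let $H_{\mathrm{tr}}$ be the orthogonal complement of the divisor classes in $H^2$. It is a birational invariant, it is functorial for generically finite correspondences, and it is cut out by an algebraic projector \cite{KMP}. At the geometric generic point, $H_{\mathrm{tr}}(\Sht)$ is thus a finite-dimensional Hecke module and a direct summand of $H_{\mathrm{tr}}(S)$. It is a quotient of $H^2_c(\Sht)$, and the kernel is built from divisor classes and classes of weight at most 1. By (S2), the $\pi$-part of $H^2_c(\Sht)$ maps isomorphically onto the generalized $\pi$-eigenspace in $H_{\mathrm{tr}}(\Sht)$.

Choose a rational Hecke operator that separates the systems of eigenvalues in $H_{\mathrm{tr}}(\Sht)$ and whose eigenvalue $a$ on $\pi$ is nonzero. Then $E=\Q(a)$. This operator, extended by zero on the rest of $H^*(S)$, is induced by a rational cycle on the generic fiber of $S\times_DS$. The closure $\Theta$ of this cycle acts on all fibers, and on relative cohomology in the $\ell$-adic and crystalline theories.

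By the Lefschetz formula, the traces of products of powers of $\Theta$ and Frobenius on a closed fiber are the same in all these theories. So the generalized $\tau(a)$-eigenspace in relative $H^2(1)$ has the Frobenius polynomials of
\[
\mathcal H_\tau=\Hom(\mathrm{pr}_1^*\sL_\tau,\mathrm{pr}_2^*\sL_\tau).
\]
This object is irreducible, so the two are isomorphic. In the crystalline case we use overconvergence of relative cohomology \cite{Laz} and the Chebotarev theorem of \cite{Abe}. For $\tau\mid v$ we choose the isomorphisms over $E_v$, using the covariant Dieudonn\'e isocrystal of $\sG$. A polynomial $e\in\Q[\Theta]$ is then the projector onto $\bigoplus\mathcal H_\tau$ in every theory. Define
\[
N(b)=e\cdot\big(\mathrm{NS}(S_b)\otimes\Q\big),
\]
with $a$ acting by $\Theta$ and with realizations given by Chern classes.

For two charts $S,S'$, the correspondence $S\times_\Sht S'$ on generic fibers identifies the images of the projectors. Its closure identifies the spaces $N(b)$ on the overlap. We use these identifications to fix the realizations on all charts.

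\emph{Step 3: proof of (1).} The space $N(b)$ is orthogonal to an ample class on each component of $S_b$. So the intersection form on it is definite, by the Hodge index theorem. The $\mathcal H_\tau$ are self-dual and pairwise non-isomorphic, hence mutually orthogonal. The intersection form is therefore the trace of a totally definite $E$-valued form. By Schur's lemma, the cup product on $\mathcal H_\tau$ is a multiple of the determinant form.

\emph{Step 4: proof of (2).} Let $\mathcal F$ be a rank 2 bundle defined over $\F_q$. Over $(x,x)$, the shtukas $\mathcal F\subset\mathcal F'\supset{}^\sigma\mathcal F=\mathcal F$ with both inclusions equal form a projective line, modulo $\Aut(\mathcal F)$. These curves are disjoint. They are contracted by forgetting $\mathcal F'$, so they have negative self-intersection. Their classes give an injection from finitely supported functions of $\mathcal F$ into $H^2_c(\Sht_{(x,x)})$. It commutes with the Hecke operators away from $x$.

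Take a nonzero $\Q$-valued function in the span of the conjugates of $\pi$. It has finite support, as it is cuspidal, and we take the truncation large enough to contain the corresponding curves. Their combination has a nonzero class in the part of $H^2_c$ belonging to the conjugates of $\pi$. By (S1), the compactly supported cohomology of the truncations is lisse on $C\times C$. So Step 2 shows that this class has nonzero image $c_0\in N(x,x)$. The curves move with $x$, so the realizations of $c_0$ are horizontal along the diagonal. They are scalars by Schur's lemma.

\emph{Step 5: proof of (3).} The partial Frobenius is a generically radicial dominant rational self-map of $\Sht$ over $\Fr\times\mathrm{id}$, and it commutes with the Hecke operators. It gives an algebraic correspondence between charts inducing $(\Fr\times\mathrm{id})^*\mathcal H_\tau\cong\mathcal H_\tau$. The inverse is a multiple of its transpose. By Schur's lemma, this isomorphism is composition with some $\phi_\tau$. Now restrict the closures of these correspondences to fibers.

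\emph{Step 6: proofs of (4) and (5).} For $p$-adic $\tau\nmid v$, the object $\mathcal H_\tau$ is isoclinic, hence constant along any arc. So if $c_v$ extends along an arc, the whole crystalline class of $c$ does. By (S3), a multiple of $c$ lifts to a line bundle over the arc.

If the arc were Zariski dense, this line bundle would give a divisor class on the geometric generic fiber of $S$. Such classes are killed by $e$, whereas $ec=c\ne0$. This proves (4).

In (5), the N\'eron--Severi group does not change under extension of algebraically closed fields. So the lifted class is defined over a finite extension of $\F(B)$. Pass to the corresponding cover, apply $e$, and transport the class to each chart. Closures of divisors then give the algebraic family.
\end{proof}

\section{\label{Sshim}Application to Shimura curves}

Call two dominant points $\xi_1,\xi_2\in C(\Omega)$ \emph{linked} if $(\xi_1,\xi_2)$ factors through a complete curve $B\to C\times C$ that carries a nonzero algebraic family $c$. By Schur's lemma each $c_\tau$ is then unique up to a scalar.

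\begin{lem}\label{link}
Being linked is an equivalence relation.
\end{lem}

\begin{proof}
Reflexivity follows from Proposition \ref{N}(2) and (5). It remains to show that if $\xi_1$ and $\xi_2$ are both linked to $\xi_3$, by families $c$ and $c'$, then $\xi_1$ is linked to $\xi_2$. Choose one curve $B$, with maps $x_1,x_2,x_3\colon B\to C$, carrying both families.

For large $a$ there is $w\in B$ with $x_2(w)=\Fr^ax_1(w)$ and $x_1(w)$ ordinary. Indeed, by Weil's bound the number of solutions, counted with multiplicity, tends to infinity with $a$. The multiplicities are eventually bounded by $\deg x_2$.

Put $x=x_1(w)$ and $y=x_3(w)$, and specialize at $w$. Then $c$ and $c'\phi^a$ lie in $N(x,y)$. This space has dimension at most 2, because $\sG_x$ is ordinary and so $\Hom_\cO(\sG_x,\sG_y)$ has rank at most 2. Choose $m\geq1$ with $\Fr^mx=x$, and put $\psi=\phi^m$ at $x$. It is not scalar, since its slopes at $v$ are distinct. So $c'\phi^a$ and $c'\phi^a\psi$ form a basis of $N(x,y)$, and
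\[
c=c'\phi^a(\alpha+\beta\psi)\qquad\text{with }\alpha,\beta\in E.
\]
Put $c''=c_0\phi^a(\alpha+\beta\psi)\in N(x,\Fr^ax)$. Then $c''_v$ is a nonzero scalar multiple of $(c'_v)^{-1}c_v$, which extends over $B$. Apply Proposition \ref{N}(5).
\end{proof}

Let $\xi\in C(K)$ be the generic point. By Lemma \ref{link}, the $\gamma\in\Aut(K/\F)$ for which $\xi$ is linked to $\gamma\xi$ form a group. Let $\Delta$ be the subgroup on which the linking family satisfies two conditions:
\begin{itemize}
\item for each $\tau\nmid v$, a scalar multiple of $c_\tau$ maps $\Lambda_\tau$ onto $\Lambda_\tau$;
\item for $\tau=\tau_0$, this multiple can be chosen to be the identity modulo $l^2$.
\end{itemize}
Then $\Delta$ contains $\Gal(K/\F(C))$. Homomorphisms of BT groups descend along purely inseparable extensions. So Lemma \ref{G}(2) shows that a multiple of $c_v$ is an isomorphism, generically and hence on all of $B$.

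\begin{lem}\label{rigid}
Fix a nontrivial valuation on $K$ over $\F$, at which $\xi$ specializes to $x$. Let $\gamma,\gamma'\in\Delta$, and suppose $\gamma\xi$ and $\gamma'\xi$ both specialize to $y$. Then the fibers $c,c'\in N(x,y)$ of their families are proportional. Moreover, $\gamma\xi$ and $\gamma'\xi$ have the same image in the deformation space of $\sG_y$.
\end{lem}

\begin{proof}
Put
\[
\theta=\frac{4\langle c,c'\rangle^2}{\langle c,c\rangle\langle c',c'\rangle}\in E.
\]
By Proposition \ref{N}(1), $\tau(\theta)=\mathrm{tr}(g_\tau)^2/\det(g_\tau)$, where $g_\tau=c_\tau^{-1}c'_\tau$. For every $\tau$, including those above $v$, a multiple of $g_\tau$ is an automorphism of a lattice. So $\theta$ is an algebraic integer. By definiteness its conjugates lie in $[0,4]$. By Kronecker's theorem, the ratio of the eigenvalues of $g_{\tau_0}$ is a root of unity. This ratio is 1 modulo $l^2$, so it is 1. Thus $\theta=4$, and $c,c'$ are proportional.

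We may therefore scale $c_v$ and $c'_v$ to be isomorphisms with the same special fiber. Then $c'_vc_v^{-1}$ is an isomorphism of deformations of $\sG_y$.
\end{proof}

For a valuation of $K$ centered at $x\in C$, we call $\F((t_x))$ its \emph{period field}. This is a subfield of the completion of $K$. It depends only on the valuation and on the isomorphism class of $\sG$ over a finite extension of $\F(C)$.

\begin{prop}\label{M}
We have $\Delta=\Gal(K/\F(M))$ for a complete curve $M$ with a finite generically separable map $C\to M$. At every valuation of $K$, the completion of $\F(M)$ is the period field. The genus of $M$ is at least 2.
\end{prop}

\begin{proof}
Choose a valuation centered at a supersingular point. For $\gamma\in\Delta$, the point $\gamma\xi$ specializes to one of the finitely many supersingular points $y$. For each $y$, Lemmas \ref{rigid} and \ref{G}(1) leave finitely many possibilities for $\gamma\xi$. So $\Gal(K/\F(C))$ has finite index in $\Delta$. Define $M$ by $\F(M)=K^\Delta$.

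Now take any valuation, centered at $x$. Embed $K$ accordingly in a separable closure $\mathbf K$ of $\F((t_x))$. Then $K$ is the algebraic closure of $\F(C)$ in $\mathbf K$. Let $\alpha\in\Gal(\mathbf K/\F((t_x)))$. The identity of $\sG_x$ extends along the arc $(\xi,\alpha\xi)$. By Proposition \ref{N}(2) and (4), this arc lies on an algebraic curve. Hence $\alpha$ preserves $K$. By Proposition \ref{N}(5), $\xi$ and $\alpha\xi$ are linked by a family whose fiber at $(x,x)$ is $c_0$. The conditions defining $\Delta$ can be checked on this fiber, so $\alpha|_K\in\Delta$.

Conversely, suppose $\gamma\in\Delta$ fixes the valuation. By Lemma \ref{rigid} with $\gamma'=1$, its continuous extension to $\mathbf K$ fixes $t_x$. Thus the decomposition group in $\Delta$ is $\Gal(\mathbf K/\F((t_x)))$. This proves the second assertion.

Finally, the linking families descend $\fs$ to $\F(M)$. The decomposition groups act trivially, because $c_0$ is scalar. So $\pi_1(M)$ has a Zariski dense representation in $PGL_2$, and the genus is at least 2.
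\end{proof}

Say that $\gamma\in\Aut(K/\F)$ \emph{preserves} $\sG$ if $\gamma^*\sG\cong\sG$ as $\cO$-modules over a finite extension of $\F(C)\cdot\gamma\F(C)$. Call a complete curve $M'$ \emph{versal} if $K$ is a separable closure of $\F(M')$, the group $\Gal(K/\F(M'))$ preserves $\sG$, and the completions of $\F(M')$ are the period fields.

The curve $M$ is versal, and so is its transform by any automorphism preserving $\sG$. The compositum of two versal curves is versal, and it is \'etale over both, since all the completions agree. Let $\breve\cO$ be the ring of integers of $\breve E$. We identify its residue field with $\F$ compatibly with the action of $\cO$ on $\mathrm{Lie}\,\sG$.

\begin{lem}\label{lift}
Versal curves have canonical lifts to $\breve\cO$. These lifts are functorial for inclusions of function fields in $K$ and for automorphisms of $K$ preserving $\sG$.
\end{lem}

\begin{proof}
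We first show that $\sG$ descends \'etale locally to a versal curve $M'$. Choose a Galois cover $C_1\to M'$ dominating $C$, on which the conjugates of $\sG$ are isomorphic. Let $I$ be the stabilizer of a point $y\in C_1$. Over $\widehat\cO_{C_1,y}$, the group $\sG$ is pulled back from the ring of $I$-invariants, which is its deformation ring. The $\cO$-linear automorphisms of $\sG$ over $C_1$ and over $\widehat\cO_{C_1,y}$ are scalars, since the generic extension class is nonzero. So for $\sigma\in I$ there is a unique isomorphism $\sigma^*\sG\cong\sG$ on $C_1$ that is the identity at $y$.

These isomorphisms form an action of $I$. Near the image of $y$, the group $\sG$ descends to $C_1/I$: away from $y$ by \'etale descent, and at $y$ by gluing with the universal deformation. The map $C_1/I\to M'$ is \'etale there. We obtain an \'etale cover of $M'$ by affine curves $D$ carrying everywhere versal $\cO$-modules $\sG_D$. On overlaps these become isomorphic on a finite cover. The cover may be taken \'etale, because an inertia element fixes the special fiber of an isomorphism, and hence fixes the isomorphism.

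We now use Xia's argument \cite{Xia}, with the deformation theory of $\cO$-modules \cite{Fa}. Across a small extension of Artinian $\breve\cO$-algebras, the lifts of $\sG_D$ to a given lift of $D$ form a torsor under the sections of the target of the Kodaira--Spencer map. That map is an isomorphism, so the infinitesimal automorphisms of the lift of $D$ act simply transitively on them. Hence the pair $(D,\sG_D)$ has a formal lift, unique up to unique isomorphism.

Scalar automorphisms of $\sG_D$ lift and act trivially on the base. The lifts of the curves $D$ therefore glue to a formal lift of $M'$, which is algebraizable. Functoriality follows from uniqueness.
\end{proof}

\begin{thm}\label{B}
Let $X\leftarrow Z\rightarrow Y$ be a correspondence of complete curves over $\F$ without a core. Suppose it has an invariant local system whose monodromy Lie algebra is $\mathfrak{sl}_2$, for example one of rank 2 with infinite monodromy. Then there is a finite \'etale correspondence $\mathscr X\leftarrow\mathscr Z\rightarrow\mathscr Y$ of smooth proper orbicurves over a finite extension of $W$, whose geometric generic fibers are Shimura curves, and a commutative diagram
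\[
\xymatrix{X\ar[d]&Z\ar[l]\ar[r]\ar[d]&Y\ar[d]\\ X_0&Z_0\ar[l]\ar[r]&Y_0.}
\]
The bottom row consists of the coarse spaces of the special fibers. The vertical maps are finite and generically separable.
\end{thm}

\begin{proof}
Each $\gamma\in\Gamma$ preserves the unique simple factor $\fs$. So $\gamma^*\sL\cong\sL$ on a finite cover, and the same holds for the crystalline companions. Hence $\gamma^*\sG$ and $\sG$ are isogenous $\cO$-modules on this cover. By Lemma \ref{G}(2), $\gamma$ preserves $\sG$.

For each $\gamma\in\Gamma$, the compositum of $M$ and $\gamma M$ is therefore an \'etale self-correspondence of $M$. It lifts with $M$ by Lemma \ref{lift}. The generic point of $M$ has infinite $\Gamma$-orbit in $M(K)$, since there is no core. We thus obtain infinitely many distinct \'etale self-correspondences of the geometric generic fiber of the lift. Over $\mathbb C$, its Fuchsian group has infinite index in its commensurator. By Margulis it is arithmetic; see \cite[Theorem 2.5]{Mo}.

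Let $M_X$ be the compositum of the finitely many conjugates of $M$ under $\Gal(K/\F(X))$. This group acts on $M_X$ through a finite quotient $\Sigma_X$. Define $M_Y$ and $\Sigma_Y$ in the same way. Let $M_Z$ be the compositum of $M_X$ and $M_Y$, and let $\Sigma_Z$ be the image of $\Gal(K/\F(Z))$ in its automorphism group. All three curves are versal and \'etale over $M$. By Lemma \ref{lift}, the finite \'etale correspondence
\[
[M_X/\Sigma_X]\leftarrow[M_Z/\Sigma_Z]\rightarrow[M_Y/\Sigma_Y]
\]
lifts to $\breve\cO$. Its generic fibers are commensurable with that of $M$, so they are Shimura curves. The vertical maps come from the inclusion $\F(M_X)^{\Sigma_X}\subset\F(X)$ and its analogues for $Y$ and $Z$.
\end{proof}

\begin{cor}\label{C}
Let $X\leftarrow Z\rightarrow Y$ be an \'etale correspondence of complete curves over $\F$ without a core. Suppose $\Gal(K_\infty/\F(X))$ is an $l$-adic Lie group whose Lie algebra is a form of $\mathfrak{sl}_2$. Then the conclusion of Theorem \ref{B} holds.
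\end{cor}

\begin{proof}
The field $K_\infty$ is obtained by taking Galois closures alternately over $X$ and $Y$, so it is unramified over both. Choose a model of the correspondence over $\F_q$. Then $K_\infty$ is Galois over $\F_q(X)$ and over $\F_q(Y)$. The groups $\Gal(K_\infty/\F(X))$ and $\Gal(K_\infty/\F(Y))$ share an open subgroup, so they have the same Lie algebra. Both arithmetic fundamental groups act on it by conjugation. This gives an invariant local system whose monodromy Lie algebra over $\Qb_l$ is $\mathfrak{sl}_2$. Apply Theorem \ref{B}.
\end{proof}

\end{document}
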